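\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\bd}{{\partial\Omega}}
\newcommand{\vps}{\varepsilon}
\newcommand{\Cl}{\mathcal C}
\newcommand{\El}{\mathcal E}

\title{The Weinstock inequality for mean convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ball is the unique maximizer of the first nonzero Steklov eigenvalue among all smooth mean convex domains of $\R^n$, $n\ge3$, with given surface area. No star-shapedness, minimizing property or topological restriction is assumed, and the estimate is quantitative. We also show that the boundary momentum inequality and the refined Weinstock inequality, which hold in the classes treated so far, are false for mean convex domains in every dimension $n\ge 3$.
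\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^n$ be a smooth domain, that is, a bounded connected open set with $C^\infty$ boundary. We write $V(\Om)$ for its volume, $P(\Om)$ for its surface area and
\begin{equation}\label{def}
\sigma(\Om)=\min\left\{\frac{\int_\Om|\nabla f|^2}{\int_\bd f^2}\ :\ f\in H^1(\Om),\ f|_\bd\ne0,\ \int_\bd f=0\right\}
\end{equation}
for its first nonzero Steklov eigenvalue. The Weinstock inequality compares $\Om$ with the unit ball $B$, of volume $\omega_n$:
\begin{equation}\label{wein}
\sigma(\Om)P(\Om)^{\frac1{n-1}}\le\sigma(B)P(B)^{\frac1{n-1}}.
\end{equation}
It was established in \cite{We} for simply connected planar domains. For $n\ge3$ a geometric hypothesis is needed, since Fraser and Schoen \cite{FS} found contractible counterexamples.

Bucur, Ferone, Nitsch and Trombetti \cite{BFNT} proved \eqref{wein} for convex sets, and a quantitative version in that class is given in \cite{GLPT}. Kwong and Wei \cite{KW} extended \eqref{wein} to star-shaped mean convex domains. Recently Gao, Wei and Zhou \cite{GWZ} reached the outward minimizing domains, those whose perimeter does not exceed that of any bounded set containing them. These three proofs use the inverse mean curvature flow. Each yields the bound
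\begin{equation}\label{mom}
\int_\bd|x|^2\ge\omega_n^{-2/n}P(\Om)V(\Om)^{2/n}
\end{equation}
for the boundary momentum. Testing \eqref{def} with the coordinates then gives a refinement of \eqref{wein}, namely
\begin{equation}\label{ref}
\sigma(\Om)\frac{P(\Om)}{V(\Om)^{\frac{n-2}n}}\le\sigma(B)\frac{P(B)}{V(B)^{\frac{n-2}n}}=n\omega_n^{2/n}.
\end{equation}

The smooth domains in all these classes are \emph{mean convex}: the sum $H$ of the principal curvatures of $\bd$ is nonnegative. Our main result is that this local condition suffices. For every smooth mean convex domain of $\R^n$, $n\ge3$, we prove \eqref{wein}, with equality only for balls and with a remainder proportional to the isoperimetric deficit. On the other hand, we show in Section \ref{counter} that \eqref{mom} and \eqref{ref} both fail in this class, for every $n\ge3$. So the earlier route to \eqref{wein} is closed.

Instead of deforming the domain, we change the test functions. The key step is to add to the identity map a solution of the Dirac equation, obtained from the Szeg\H o decomposition of a quadratic polynomial on $\bd$. Mean convexity bounds the energy of this correction through the spinorial Reilly formula. This settles the case of moderate isoperimetric ratio. When the ratio is large, an elementary bound is enough for $n\ge4$. For $n=3$ we need a second correction, applied this time to the stereographic projection.

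\section{Main result}

\begin{theorem}\label{main}
Let $n\ge3$. There is $c_n>0$ such that every smooth mean convex domain $\Om\subset\R^n$ satisfies
\begin{equation}\label{quant}
\sigma(\Om)\le\sigma(\Om^\star)\left[1-c_n\Big(1-\frac{V(\Om)}{V(\Om^\star)}\Big)\right],
\end{equation}
where $\Om^\star$ is a ball with $P(\Om^\star)=P(\Om)$. In particular \eqref{wein} holds, with equality if and only if $\Om$ is a ball.
\end{theorem}

Throughout this section $\Om$ is smooth and mean convex, $\nu$ is its outer unit normal, and
\[
\sigma=\sigma(\Om),\qquad r=|x|,\qquad \rho=\big(V(\Om)/\omega_n\big)^{1/n}.
\]
We shall use that, among sets of volume $V(\Om)$, the centered ball $B_\rho$ maximizes the integral of a decreasing function of $r$ and minimizes that of an increasing one. The proof has four steps.

\subsection{Step 1. A bound in terms of the volume}

The first estimate is known and does not need mean convexity; see \cite{Vi} for sharp bounds of this type.

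\begin{lemma}\label{equator}
We have $\sigma P(\Om)\le\frac{n-1}{n-2}\,n\omega_n\rho^{n-2}$.
\end{lemma}

\begin{proof}
Place the origin at a minimum of the $C^1$ function $p\mapsto\int_\bd|x-p|$. The components of $x/r$ are then admissible in \eqref{def}. Summing over them gives $\sigma P(\Om)\le\int_\Om(n-1)r^{-2}\le\int_{B_\rho}(n-1)r^{-2}$.
\end{proof}

\subsection{Step 2. A better bound in dimension three}

For $n=3$ we have to lower the factor $2$ in Lemma \ref{equator}.

\begin{proposition}\label{three}
If $n=3$, then $\sigma P(\Om)\le\frac85\cdot4\pi\rho$.
\end{proposition}

Set
\[
q=\frac2{1+r^2},\qquad X=(qx,1-q),\qquad T_j=(e_j,0)+qx_j(-x,1).
\]
Thus $X$ is the inverse stereographic projection and $X,T_1,T_2,T_3$ is an orthonormal frame of $\R^4$. Direct computation gives
\begin{gather*}
\partial_iX=qT_i,\qquad \partial_iT_j=-qx_jT_i+q\delta_{ij}\Big(\sum_kx_kT_k-X\Big),\\
q^2r^2=q(2-q),\qquad\nabla q=-q^2x,\qquad\Delta q=q^2(1-2q),\qquad\Delta (q^2)=6q^3(1-q).
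\end{gather*}
Let $u$ solve
\begin{equation}\label{u}
-\Delta u+(4+6q)u=q\ \text{ in }\Om,\qquad u=0\ \text{ on }\bd,
\end{equation}
and define
\[
\Psi=(1-3u)X+\sum_j(\partial_ju)\,T_j .
\]

\begin{lemma}\label{Psi}
We have $|\Psi|\ge1$ on $\bd$, and
\[
\int_\bd|\Psi-X|\le\int_\Om q,\qquad\int_\Om|\nabla\Psi|^2\le\frac85\cdot4\pi\rho .
\]
\end{lemma}

\begin{proof}
On $\bd$ we have $|\Psi|^2=1+|\nabla u|^2$ and $|\Psi-X|=|\nabla u|$. The maximum principle gives $u\ge0$, so $\int_\bd|\nabla u|=-\int_\Om\Delta u\le\int_\Om q$.

To estimate the energy, put $h=1-3u$ and $z=x\cdot\nabla u$. Then
\[
\partial_i\Psi=-(3+q)(\partial_iu)X+\sum_k\big[\partial_{ik}u+q(h-z)\delta_{ik}+qx_k\partial_iu\big]T_k,
\]
and therefore
\begin{align*}
|\nabla\Psi|^2={}&|\nabla^2u|^2+2qh\Delta u+2q\big[\nabla^2u(x,\nabla u)-z\Delta u\big]\\
&+q^2\big(3h^2-4hz+z^2+r^2|\nabla u|^2\big)+(3+q)^2|\nabla u|^2 .
\end{align*}
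Reilly's formula \cite{Re} and $H\ge0$ give
\[
\int_\Om|\nabla^2u|^2=\int_\Om(\Delta u)^2-\int_\bd H|\nabla u|^2\le\int_\Om(\Delta u)^2 .
\]
The field $q(|\nabla u|^2x-z\nabla u)$ is tangent to $\bd$. Integrating its divergence we get
\[
\int_\Om q\big[\nabla^2u(x,\nabla u)-z\Delta u\big]=\int_\Om\big[(q^2r^2-2q)|\nabla u|^2-q^2z^2\big].
\]
We substitute these two relations and discard the resulting term $-q^2z^2$. With $a=9+8q-2q^2$, this leaves
\[
\int_\Om|\nabla\Psi|^2\le\int_\Om\big[(\Delta u+qh)^2+2q^2h^2-4q^2hz+a|\nabla u|^2\big].
\]
By \eqref{u}, $\Delta u+qh=(4+3q)u$. Integration by parts gives
\begin{align*}
-4\int_\Om q^2hz&=4\int_\Om\nabla q\cdot\nabla\big(u-\tfrac32u^2\big)=\int_\Om q^2(2q-1)(4u-6u^2),\\
\int_\Om a|\nabla u|^2&=\int_\Om\big[aqu-a(4+6q)u^2+\tfrac12u^2\Delta a\big],
\end{align*}
where $\frac12\Delta a=4q^2-14q^3+6q^4$. Collecting powers of $u$, we find
\[
\int_\Om|\nabla\Psi|^2\le\int_\Om\big(2q^2+qLu-Mu^2\big),
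\]
with $L=9-8q+6q^2$ and $M=20+62q+3q^2+14q^3-6q^4$. Note that $M>0$, because $0<q\le2$. Moreover
\begin{align*}
7M-10q(2-q)L^2={}&\tfrac52(12q^3-28q^2+18q-3)^2+(23q^2-43q+10)^2\\
&+26q^2(q-2)^2+3q^4+\big(68q^2-56q+\tfrac{35}2\big),
\end{align*}
which is positive since the last quadratic has negative discriminant. Hence
\[
qLu-Mu^2\le\frac{q^2L^2}{4M}=\frac{q(2-q)L^2}{4Mr^2}\le\frac7{40r^2}.
\]
Replacing $\Om$ by $B_\rho$ in the integral of $2q^2+\frac{7}{40}r^{-2}$, we obtain
\[
\int_\Om|\nabla\Psi|^2\le4\pi\Big(F(\rho)+\frac7{40}\rho\Big),\qquad F(\rho)=4\arctan\rho-\frac{4\rho}{1+\rho^2}.
\]

It remains to check that $F(\rho)\le\frac{57}{40}\rho$. As $F'=8\rho^2/(1+\rho^2)^2$, the function $F$ is convex on $[0,1]$ and concave on $[1,\infty)$. On $[0,1]$ we thus have $F\le(\pi-2)\rho$. On $[1,\infty)$ the tangents at $\sqrt3$ and at $2$ give $F\le1.5\rho-0.141$ and $F\le1.28\rho+0.27$. The first bound suffices for $\rho\le15/8$ and the second for $\rho\ge15/8$.
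\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
We adapt the balancing argument of Hersch \cite{He}, which is applied to the uncorrected map $X$ in \cite{FS}. For $p\in\R^3$ and $b>0$, construct $\Psi$ on the domain $(\Om-p)/b$ and set $\Psi_{p,b}(x)=\Psi((x-p)/b)$ for $x\in\overline\Om$. By scaling, $|\Psi_{p,b}|\ge1$ on $\bd$, the energy of $\Psi_{p,b}$ is at most $\frac85\cdot4\pi\rho$, and
\begin{equation}\label{err}
\int_\bd\Big|\Psi_{p,b}-X\Big(\frac{x-p}b\Big)\Big|\le\int_\Om\frac{2b}{b^2+|x-p|^2}.
\end{equation}
Let $\bar\Psi(p,b)$ be the average of $\Psi_{p,b}$ on $\bd$. It is continuous for $b>0$. The right side of \eqref{err} is $O(b)$ uniformly in $p$, so $\bar\Psi$ extends continuously to $b=0$ with the value $e_4$.

On the hemisphere $|p|^2+b^2=R^2$, $b>0$, we have $\bar\Psi(p,b)=X(-p/b)+O(1/R)$. This follows from \eqref{err} and from the fact that the differential of $x\mapsto X((x-p)/b)$ has norm $2b/(b^2+|x-p|^2)$. The map $X(-p/b)$ sends the open hemisphere homeomorphically onto $\mathbb S^3\setminus\{e_4\}$. Extended by $e_4$ on the flat face, it has degree $\pm1$ on the boundary of the half ball. For large $R$, therefore, $\bar\Psi$ vanishes at some interior point $(p,b)$. The four components of $\Psi_{p,b}$ are then admissible in \eqref{def}, and we sum over them.
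\end{proof}

\subsection{Step 3. Correcting the coordinate functions}

From now until the end of the section we scale $\Om$ so that $P(\Om)=n\omega_n$. Then $\sigma(\Om^\star)=1$, and $\rho\le1$ with equality only for balls. We also \emph{divide both the volume measure and the surface measure by $n\omega_n$}. Setting $v=\rho^n$, we have
\[
\int_\bd1=1,\qquad\int_\bd x\cdot\nu=n\int_\Om1=v.
\]
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\bd)$, and $E(f)=\int_\Om|\nabla f|^2$. As in \cite{Br}, the centered momentum $W_0=\min_p\int_\bd|x-p|^2$ satisfies
\begin{equation}\label{W0}
\rho v\le W_0\le v/\sigma .
\end{equation}
Indeed, for any origin $\int_\bd r^2\ge\int_\bd r\,x\cdot\nu=(n+1)\int_\Om r\ge\rho^{n+1}$. The upper bound follows by testing \eqref{def} with the coordinates.

Let $\Cl\supset\R\oplus\R^n$ be the real Clifford algebra with relations $e_ie_j+e_je_i=2\delta_{ij}$. We give it the scalar product for which the monomials $e_{i_1}\cdots e_{i_k}$, $i_1<\dots<i_k$, are orthonormal. Left multiplication by a unit vector is then a symmetric isometry. We write $f=f_0+f'$, where $f_0=\langle f,1\rangle$ is the scalar part of $f\in\Cl$. The Dirac operator $D=\sum e_i\partial_i$ satisfies $D^2=\Delta$, $Dx=n$ and
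\begin{equation}\label{green}
\int_\Om\big(\langle Df,g\rangle+\langle f,Dg\rangle\big)=(\nu f,g).
\end{equation}
In particular $\int_\bd\nu f=\int_\Om Df$.

We need two classical facts, whose proofs are recalled in the Appendix. The first is the spinorial Reilly formula under a local boundary condition (compare \cite{HMR}). The second is the Szeg\H o decomposition (compare \cite{BL}).

\begin{lemma}\label{reilly}
Let $N(f)=\int_\Om|Df|^2-E(f)$. If $f,g\in C^\infty(\overline\Om,\Cl)$ and $f=\nu g$ on $\bd$, then $N(f)+N(g)=\int_\bd H|g|^2\ge0$.
\end{lemma}

\begin{lemma}\label{szego}
For every $G\in C^\infty(\bd,\Cl)$ there are $\phi,\chi\in C^\infty(\overline\Om,\Cl)$ with $D\phi=D\chi=0$ in $\Om$ and $G=\phi+\nu\chi$ on $\bd$. They satisfy $(\phi,\nu\chi)=0$.
\end{lemma}

Put $\vps=\max\{1-\sigma,0\}$ and introduce the affine functions
\begin{align*}
\Gamma_1(w)&=\tfrac23w+\tfrac13v+\tfrac{n+1}n(\rho^2-vw)-1,\\
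\Gamma_2(w)&=\tfrac{49}{50}w+\tfrac1{50}v+3(\rho^2-vw)-\tfrac{33}{25}.
\end{align*}

\begin{proposition}\label{key}
There are absolute constants $\vps_0,C>0$ such that, if $\vps\le\vps_0$, then
\[
v\min\{\Gamma_j(\rho),\Gamma_j(1)\}\le C\vps
\]
for $j=1$, and also for $j=2$ when $n=3$.
\end{proposition}

\begin{proof}
We treat the two cases together, with the following parameters:
\[
\begin{array}{c|ccccc}
 &t&s&\mu&k&\gamma\\\hline
j=1&2&0&2&(n+1)/n&1/3\\
j=2&3&2/5&1&2&1/50
\end{array}
\]

\emph{The test functions.} Choose the origin so that
\begin{equation}\label{origin}
t\int_\Om x+(1+s)\int_\bd x=0 .
\end{equation}
Let $W=\|x\|^2$ and $\zeta=(r^2-W)/2$. On $\bd$ we split the Clifford product $\nu x$ as
\[
\nu x=v+\xi+y,\qquad\xi=x\cdot\nu-v,\qquad y=(\nu x)'.
\]
Since $\int_\bd\nu x=\int_\Om Dx=v$, the functions $\zeta,\xi,y$ all have zero mean on $\bd$, and
\begin{equation}\label{pyth}
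\|\xi\|^2+\|y\|^2=W-v^2 .
\end{equation}
Apply Lemma \ref{szego} to $G=t\zeta+s(\nu x-v)$ and put $\eta=\nu\chi$. By \eqref{green}, $\int_\bd\eta=\int_\bd\nu\phi=0$. Hence
\[
\int_\bd\phi=\int_\bd G=0,\qquad\int_\bd\chi=\int_\bd\nu G=t\int_\Om x+s\int_\bd x .
\]
In view of \eqref{origin}, the function $\phi_0$ and all components of $x+\chi$ have zero mean on $\bd$.

\emph{Their energy.} Since $\sum_i\langle e_i,\partial_i\chi\rangle=(D\chi)_0=0$, we have $E(x+\chi)=v+E(\chi)$. The equation $D\phi=0$ implies $|\partial_1\phi|^2\le(n-1)\sum_{i\ge2}|\partial_i\phi|^2$ in any orthonormal coordinates. Taking the first axis along $\nabla\phi_0$, we get the Stein--Weiss inequality \cite{SW} in the form $\frac n{n-1}|\nabla\phi_0|^2\le|\nabla\phi|^2$. So \eqref{def} yields
\[
\sigma S\le v+E(\chi)+E(\phi),\qquad\text{where}\quad S=\|x+\chi\|^2+\frac n{n-1}\|\phi_0\|^2 .
\]
The functions $f=t\zeta-sv-\phi$ and $g=\chi-sx$ satisfy $f=\nu g$ on $\bd$. As $Df=tx$ and $Dg=-ns$,
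\[
N(f)=2t\int_\Om x\cdot\nabla\phi_0-E(\phi),\qquad N(g)=(n-1)s^2v-E(\chi).
\]
Formula \eqref{green} gives $(\nu x,\phi)=n\int_\Om\phi_0$, and so
\[
\int_\Om x\cdot\nabla\phi_0=(x\cdot\nu,\phi_0)-n\int_\Om\phi_0=-(y,\phi').
\]
By Lemma \ref{reilly} we conclude that
\begin{equation}\label{upper}
\sigma S+2t(y,\phi')\le v+(n-1)s^2v .
\end{equation}

\emph{Their boundary norm.} We have $\|x+\chi\|^2=\|\nu x+\eta\|^2=W+2(\xi+y,\eta)+\|\eta\|^2$, and also
\[
\phi_0+\eta_0=t\zeta+s\xi,\qquad\eta'=sy-\phi',\qquad(\phi,\eta)=0 .
\]
Subtracting the null term $\mu(\phi,\eta)$, we can therefore write
\[
S+2t(y,\phi')=W+kt(\xi,\zeta)+\int_\bd(Q_0+Q_1),
\]
where
\begin{align*}
Q_0&=\eta_0^2-\mu\phi_0\eta_0+\tfrac n{n-1}\phi_0^2+(2-k)\xi\eta_0-k\xi\phi_0+ks\,\xi^2,\\
Q_1&=(2s+s^2)|y|^2+\big(2t-2-(2+\mu)s\big)\langle y,\phi'\rangle+(1+\mu)|\phi'|^2 .
\end{align*}
We complete squares. For $j=1$,
\begin{align*}
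Q_0&=(\eta_0-\phi_0)^2+\tfrac{n-1}n\xi(\eta_0-\phi_0)+\tfrac1{n-1}\phi_0^2-\tfrac2n\xi\phi_0\ge-\tfrac{(n-1)(n+3)}{4n^2}\xi^2\ge-\tfrac13\xi^2,\\
Q_1&=2\langle y,\phi'\rangle+3|\phi'|^2\ge-\tfrac13|y|^2 .
\end{align*}
For $j=2$ and $n=3$,
\begin{align*}
Q_0&=\big(\eta_0-\tfrac12\phi_0\big)^2+\tfrac54\big(\phi_0-\tfrac45\xi\big)^2\ge0,\\
Q_1&=\tfrac{24}{25}|y|^2+\tfrac{14}5\langle y,\phi'\rangle+2|\phi'|^2\ge-\tfrac1{50}|y|^2 .
\end{align*}
In both cases $\int_\bd(Q_0+Q_1)\ge-\gamma(W-v^2)$, by \eqref{pyth}.

Next let $\bar x=\int_\bd x$, so that $W=W_0+|\bar x|^2$. By \eqref{origin} the barycenter of $\Om$ is $x_\Om=-\frac{n(1+s)}{tv}\bar x$. Since $t\le n$ and $v\le1$, we have $|x_\Om|\ge|\bar x|$. The divergence theorem then gives
\begin{align*}
2(\xi,\zeta)&=(n+2)\int_\Om r^2-vW\\
&=(n+2)\int_\Om|x-x_\Om|^2+\frac{n+2}nv|x_\Om|^2-vW\ge v(\rho^2-W_0).
\end{align*}
Combining these estimates with \eqref{upper}, we arrive at
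\begin{equation}\label{almost}
(1-\gamma)W+\gamma v^2+\frac{kt}2v(\rho^2-W_0)-v-(n-1)s^2v\le\vps S .
\end{equation}

\emph{The error term.} Suppose that $\vps\le1/2$. We have $\|y\|\le\sqrt W$ and $\|\phi'\|\le s\|y\|+\|\chi\|\le2\sqrt W+\sqrt S$. So \eqref{upper} gives $S\le C_1(1+W)$, with $C_1$ absolute. If also $C_1\vps\le1/2$, then $(1-\gamma-C_1\vps)W\ge(1-\gamma-C_1\vps)W_0$, and \eqref{almost} implies
\[
v\,\Gamma_j(W_0/v)\le C_1\vps(1+W_0).
\]
By \eqref{W0}, $W_0/v\in[\rho,1+2\vps]$. Since $\Gamma_j$ is affine with slope at most $3$ in absolute value, the proposition follows.
\end{proof}

\subsection{Step 4. The estimates cover all values of the volume}

\begin{lemma}\label{poly}
If $\frac45\le\rho\le1$, then $\min\{\Gamma_1(\rho),\Gamma_1(1)\}\ge\frac1{25}(1-\rho)$. If $n=3$ and $0.62\le\rho\le\frac45$, then $\min\{\Gamma_2(\rho),\Gamma_2(1)\}\ge\frac1{500}$.
\end{lemma}

\begin{proof}
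With $k=(n+1)/n$ we have
\begin{align*}
\Gamma_1(\rho)&=(1-\rho)\Big[\big(k\rho-\tfrac13\big)(\rho+\dots+\rho^{n-1})-1\Big],\\
\Gamma_1(1)&=(1-\rho)\Big[\big(k-\tfrac13\big)(\rho^2+\dots+\rho^{n-1})-\tfrac{1+\rho}3\Big].
\end{align*}
The product in the first bracket increases with $\rho\geq\frac45$. At $\rho=\frac45$ it equals $\frac{11}{15}\cdot1.44$ for $n=3$ and $\frac23\cdot1.952$ for $n=4$, and it is at least $\frac7{15}\cdot2.36$ for $n\ge5$. All three numbers exceed $1.05$. The second bracket is at least $\rho^2-\frac{1+\rho}3\ge\frac1{25}$. Here we use $k-\frac13=1$ for $n=3$, and $\frac23(1+\rho)\ge1$ for $n\ge4$.

For $n=3$,
\[
\Gamma_2(\rho)=0.98\rho+3\rho^2+0.02\rho^3-3\rho^4-1.32,\qquad\Gamma_2(1)=3\rho^2-2.98\rho^3-0.34 .
\]
Both are concave functions of $\rho\in[0.62,0.8]$. At the two endpoints the first exceeds $0.002$ and $0.16$, and the second exceeds $0.1$ and $0.05$.
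\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that $1-\rho\le C_n\vps$, with $C_n$ depending only on $n$. We may assume that $\vps\le\min\{\vps_0,\frac1{125}\}$. If $n\ge4$, Lemma \ref{equator} gives $\rho^2\ge\rho^{n-2}\ge\frac23(1-\vps)$, whence $\rho\ge\frac45$. If $n=3$, Proposition \ref{three} gives $\rho\ge\frac58(1-\vps)\ge0.62$. In either case the claim follows from Proposition \ref{key} and Lemma \ref{poly}.

If $\Om$ is not a ball, then $\rho<1$. The claim forces $\vps>0$, and so
\[
1-\sigma=\vps\ge\frac{1-\rho}{C_n}\ge\frac{1-\rho^n}{nC_n}.
\]
This is \eqref{quant}. For a ball, \eqref{quant} is an equality.
\end{proof}

\section{Failure of the refined inequalities}\label{counter}

For outward minimizing domains, \eqref{ref} says that the bracket in \eqref{quant} can be replaced by $(V(\Om)/V(\Om^\star))^{(n-2)/n}$. Mean convexity alone does not allow this. In this section the measures are the usual ones.

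\begin{theorem}\label{fail}
For every $n\ge3$ there is a smooth mean convex domain of $\R^n$ which violates \eqref{ref}. When the barycenter of its boundary is at the origin, it also violates \eqref{mom}.
\end{theorem}

The example is an ellipsoid filled with thin plates joined by tubes. Its Steklov problem approximates a weighted Neumann problem, an idea developed for perforated domains in \cite{GHL}. We first choose the weight.

\begin{lemma}\label{weight}
There is a continuous function $m\ge0$ on $\overline B$ such that
\[
\int_Bm>n\omega_n\Big(\frac{n-1}{n-2}\Big)^{\frac{n-1}n},\qquad\min_{c\in\R}\int_Bm(f-c)^2\le\int_B|\nabla f|^2\quad\text{for all }f\in H^1(B).
\]
\end{lemma}

\begin{proof}
Let $b^{n-2}=1/n$ and $b<b_1<1$. Take $g$ smooth and concave on $[0,1]$, equal to $r$ on $[0,b]$ and constant on $[b_1,1]$. Put
\[
m(r)=\frac{n-1}{r^2}-\frac{(r^{n-1}g')'}{r^{n-1}g}.
\]
Then $m=0$ on $[0,b]$. Since $g''\le0$ and $0\le rg'\le g$, we have $m\ge0$ and
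\[
\frac{n-1-b_1^{n-2}}{n-2}\le\int_0^1m\,r^{n-1}dr=\frac{n-1}{n-2}-\int_0^1\frac{g'^2}{g^2}r^{n-1}dr\le\frac{n-1}{n-2}\le2 .
\]
As $1-\frac1{n(n-1)}>(1-\frac1{n-1})^{1/n}$, the first assertion holds for $b_1$ close to $b$.

For the second, it is enough to treat separately radial functions and functions with zero mean on every centered sphere. For the latter,
\[
\int_B|\nabla f|^2\ge\int_B\Big[(\partial_rf)^2+\frac{n-1}{r^2}f^2\Big]=\int_B\Big[mf^2+g^2\big(\partial_r(f/g)\big)^2\Big].
\]
For radial $f$, the squared oscillation on $[b,1]$ is at most $\frac{b^{2-n}-1}{n-2}\int_b^1(\partial_rf)^2r^{n-1}dr$, and $\frac{b^{2-n}-1}{n-2}\le2$. We conclude by taking for $c$ the midpoint of $f([b,1])$.
\end{proof}

We shall use the local handle construction of Lawson and Michelsohn \cite[\S3]{LM}. Suppose that $n\ge3$ and that an arc outside a smooth open set meets its boundary orthogonally at the two endpoints, where $H>0$. Then one can attach a thin round tube along the arc, changing the set only in a prescribed neighborhood of the arc, so that the new boundary is smooth and $H>0$ on the modified part.

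\begin{proof}[Proof of Theorem \ref{fail}]
Since \eqref{mom} implies \eqref{ref}, only the first statement needs proof. Let $A$ be the diagonal matrix with entries $a_1=\dots=a_{n-1}=\frac{n-2}{n-1}$ and $a_n=1$. Fix $\theta\in(0,1)$.

\emph{The plates.} Let $\tau>0$ be small, and let $1/\delta$ be a large multiple of $n-1$. Divide the cell $Y=[0,1]^n$ into the layers
\[
L_i=Y\cap\{i-1\le(n-1)x_n\le i\},\qquad i=1,\dots,n-1 .
\]
Cut $L_i$ into thin boxes by the hyperplanes $x_i\in\delta\mathbb Z$, and discard the first and the last box. In each remaining box $\prod_k[c_k,d_k]$ place the plate
\[
\Big\{x:\ \sum_k\Big[\psi\Big(\frac{x_k-c_k}\delta\Big)+\psi\Big(\frac{d_k-x_k}\delta\Big)\Big]<1\Big\}.
\]
Here $\psi$ is smooth, $\psi''>0$ on $[0,1)$, $\psi=0$ on $[1,\infty)$, $\psi(0)>1$ and $\psi(\tau)<\frac1{2n}$. Each plate is smooth, convex and compactly contained in the open box. It contains all points of the box at distance at least $\tau\delta$ from its faces. Repeat the layers and the plates periodically.

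\emph{The tubes.} Consider the rows of cubes of the grid $\delta\mathbb Z^n$. Call a row parallel to $e_k$ \emph{conducting} if it touches no layer face parallel to $e_k$ and, when $k<n$, does not run inside the copies of $L_k$. Wherever a conducting row crosses a layer face, join the two consecutive plates by a tube along the axis of the row, inside the two cubes adjacent to that face.

In either of these cubes the plate has the form $\{\psi(t_k)+\psi(t_i)+\psi(1-t_i)<1\}$, in rescaled coordinates $t\in[0,1]^n$. So the axis meets it orthogonally at a point where $H>0$. Up to scaling and congruence, the junctions can be taken from a finite list independent of $\delta$. A junction cube belongs to only one conducting row. The tubes connect all plates of a cell, and they connect any two adjacent cells.

Define a periodic field $J^k$ as follows. In each conducting row parallel to $e_k$, away from the junction cubes, let $J^k=e_k$ on the coaxial prism of width $(1-2\tau)\delta$. Continue it through each junction as the gradient of a harmonic function whose Neumann data are $\pm1$ on the two ends of the prisms and zero on the rest of the boundary. Elsewhere let $J^k=0$. Then $J^k\in L^2_{\rm loc}$ is divergence free in $\R^n$ and vanishes outside the plates and tubes. It has no flux through the cell faces parallel to $e_k$, and
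\[
\int_YJ^k=\alpha_ke_k,\qquad\int_YJ^k\cdot J^l=\beta_k\delta_{kl}.
\]
There are $O(\delta^{1-n})$ junctions per cell, each contributing $O(\delta^n)$. Hence $\alpha_k$ and $\beta_k$ tend to $(1-2\tau)^{n-1}a_k$ as $\delta\to0$. We fix $\tau$, and then $\delta$, so that $\alpha_k^2/\beta_k\ge\theta a_k$ for all $k$.

\emph{The domains.} Let $P_0$ be the boundary area in one cell. We also need a \emph{heavy} version of the cell. In a corner cube of one box, which lies in no conducting row, place finitely many disjoint small balls outside the plate and join them to it by tubes. The boundary area $P_1$ in the heavy cell can be made as large as we wish, and the fields $J^k$ are unaffected.

Let $\El=A^{1/2}B$ and $\tilde m(x)=m(A^{-1/2}x)$. Put a scaled copy of the ordinary or of the heavy cell in each cube $\vps(z+Y)\subset\El$, $z\in\mathbb Z^n$, omitting the tubes toward missing neighbors. Distribute the heavy cells so that the indicator of their union converges weakly to $\tilde m/\max m$ as $\vps\to0$. We obtain smooth mean convex domains $\Om_\vps\subset\El$. The surface measure of $\partial\Om_\vps$, multiplied by $\vps$, converges to $w\,dx$, where
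\[
w=P_0+\kappa\tilde m,\qquad\kappa=(P_1-P_0)/\max m .
\]

\emph{The limit.} By Lemma \ref{equator}, $\sigma(\Om_\vps)/\vps$ is bounded, so it tends to some $\Lambda$ along a sequence. Let $f_\vps$ be a first eigenfunction with $\vps\int_{\partial\Om_\vps}f_\vps^2=1$, so that $\int_{\Om_\vps}|\nabla f_\vps|^2\to\Lambda$. Let $\bar f_\vps$ be equal, in each cell, to the average of $f_\vps$ over the part of $\Om_\vps$ in that cell, and zero outside the cells.

Only finitely many shapes of cells, and of pairs of adjacent cells, occur. Their Poincar\'e and trace inequalities give
\[
\int_{\Om_\vps}(f_\vps-\bar f_\vps)^2+\vps\int_{\partial\Om_\vps}(f_\vps-\bar f_\vps)^2=O(\vps^2).
\]
They also show that $\bar f_\vps$ and its difference quotients between adjacent cells are bounded in $L^2$. Along a subsequence, $\bar f_\vps$ thus converges in $L^2_{\rm loc}(\El)$ to some $f\in H^1(\El)$.

The convergence holds in $L^2(\El)$. Indeed, near each point of $\partial\El$ some coordinate direction is uniformly transversal to $\partial\El$, and the lines of cells in that direction have length bounded below. The one-dimensional discrete Sobolev inequality on these lines bounds the integral of $\bar f_\vps^2$ over the $d$-neighborhood of $\partial\El$ by $O(d+\vps)$. It follows that $\int_\El wf=0$ and $\int_\El wf^2=1$.

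Given $\varphi_k\in C_c^\infty(\El)$, set $J_\vps=\sum_k\varphi_kJ^k(x/\vps)$. For small $\vps$ this field vanishes outside $\Om_\vps$, and its divergence in $\R^n$ is $\sum_k\nabla\varphi_k\cdot J^k(x/\vps)$. Passing to the limit in
\[
\int_{\Om_\vps}|\nabla f_\vps|^2\ge-2\int_{\Om_\vps}f_\vps\operatorname{div}J_\vps-\int_{\Om_\vps}|J_\vps|^2
\]
we get $\Lambda\ge\sum_k\int_\El(2\alpha_k\varphi_k\partial_kf-\beta_k\varphi_k^2)$. Optimizing in $\varphi_k$ gives $\Lambda\ge\theta\int_\El A\nabla f\cdot\nabla f$.

Let $c$ be the mean of $f$ with respect to $\tilde m\,dx$. By Lemma \ref{weight} and the Poincar\'e inequality in $\El$,
\[
1\le\int_\El w(f-c)^2\le(CP_0+\kappa)\int_\El A\nabla f\cdot\nabla f,
\]
where $C$ depends only on $n$ and $m$. Moreover $\vps P(\Om_\vps)\to\int_\El w\ge\kappa(\det A)^{1/2}\int_Bm$, and $V(\Om_\vps)\le\omega_n(\det A)^{1/2}$. Along our sequence, therefore,
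\[
\liminf\ \sigma(\Om_\vps)\frac{P(\Om_\vps)}{V(\Om_\vps)^{\frac{n-2}n}}\ge\frac{\theta\kappa}{CP_0+\kappa}\,\omega_n^{-\frac{n-2}n}\Big(\frac{n-2}{n-1}\Big)^{\frac{n-1}n}\int_Bm .
\]
By Lemma \ref{weight}, the right side exceeds $n\omega_n^{2/n}$ if $\theta$ is close to $1$ and $P_1$ is then taken large.
\end{proof}

\section{Appendix}

For completeness we prove the two classical lemmas used in Step 3.

\begin{proof}[Proof of Lemma \ref{reilly}]
Let $D_T=D-\nu\partial_\nu$, which involves only tangential derivatives. The identity
\[
|Df|^2-|\nabla f|^2=\sum_i\partial_i\langle f,e_iDf-\partial_if\rangle
\]
gives $N(f)=(\nu f,D_Tf)$. In a frame of principal directions one sees that $D_T\nu=H$. Since $\nu$ anticommutes with tangent vectors, $D_T(\nu g)=Hg-\nu D_Tg$. So if $f=\nu g$ on $\bd$, then $N(f)=(g,Hg-\nu D_Tg)=\int_\bd H|g|^2-N(g)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{szego}]
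The orthogonality is \eqref{green}. For the existence, we check that the boundary operator $\phi+\nu\chi$ satisfies the Lopatinskii--Shapiro condition for $D\oplus D$. In a half space, the decaying solutions of $D\phi=0$ with tangential frequency $\lambda\ne0$ correspond to one eigenspace $\mathcal S$ of the involution $i\nu\lambda/|\lambda|$ of $\Cl\otimes\mathbb C$. Multiplication by $\nu$ exchanges the two eigenspaces. Hence $(\phi,\chi)\mapsto\phi+\nu\chi$ maps $\mathcal S\times\mathcal S$ isomorphically onto $\Cl\otimes\mathbb C$, as required.

The boundary problem is thus Fredholm, with smooth kernel and cokernel, and smooth data give smooth solutions \cite[\S20.1]{Ho}. By \eqref{green}, the kernel and the cokernel consist of the pairs with $D\phi=D\chi=0$ in $\Om$ and, respectively, $\phi=-\nu\chi$ or $\phi=\nu\chi$ on $\bd$. Orthogonality forces such a pair to vanish on $\bd$. Being harmonic, it vanishes in $\Om$. The problem is therefore uniquely solvable.
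\end{proof}

\end{document}
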